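\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}
\title{A Sharp Degree Bound for Tverberg Colorings of a Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equitable, proportional, and strong coloring each ask for a proper coloring with balanced classes. Tverberg graphs express a geometric form of this demand: the images of $q$ color classes under an arbitrary continuous map must share a point. It has been conjectured that there is a constant $K$ such that $G$ is a Tverberg graph whenever $q$ is a prime power and $q>K\Delta(G)$. The known sufficient bound is quadratic in $\Delta(G)$. We prove the conjecture with the optimal constant $K=2$. In fact $q>\Delta(G)+\col(G)-1$ suffices, and this is best possible for every prime power. The threshold is therefore the same as the bound on the proportional choice number recently found by Grace and Mudrock. The proof replaces topological connectivity with a splitting property of the graph polynomial, obtained from the modular representation theory of $\SL_2$. Under the same hypothesis, $G$ remains $(q-1)$-choosable when any vertex-disjoint cliques of order $q-1$ are added, and the Alon--Frankl--Lov\'asz theorem remains true when only independent sets of $G$ are colored.
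\end{abstract}

\section{Introduction} \label{intro}

Our graphs are finite and simple and have at least one vertex. Terms not defined here can be found in West~\cite{W01}. We put $\N=\{1,2,\ldots\}$ and $[m]=\{1,\ldots,m\}$. For a graph $G$, the degree of a vertex $v$ is $d_G(v)$, the maximum degree is $\Delta(G)$, and the subgraph induced by $U\subseteq V(G)$ is $G[U]$. The \emph{coloring number} $\col(G)$ is one more than the largest minimum degree of a subgraph of $G$. A \emph{$k$-assignment} $L$ gives each vertex a list of $k$ colors, and an \emph{$L$-coloring} picks each vertex's color from its list.

We need one further parameter. Let $\tau(G)$ be the least nonnegative integer $k$ such that every subgraph $H$ of $G$ with an edge has an edge $uv$ with $d_H(u)+d_H(v)\le k$. Passing to a subgraph cannot increase $\tau$, and adding isolated vertices does not change it. If $G$ has an edge, then
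\begin{equation}\label{eq: tau}
\Delta(G)+1\le \tau(G)\le \Delta(G)+\col(G)-1\le 2\Delta(G).
\end{equation}
For the first inequality, let $H$ be a largest star. For the second, take an edge at a non-isolated vertex of least degree in $H$.

\subsection{Balanced Colorings and Tverberg Graphs}

A proper coloring is \emph{equitable} if its class sizes differ by at most one. Hajnal and Szemer\'edi~\cite{HS70} showed that $\Delta(G)+1$ colors suffice for such a coloring, and Kostochka, Pelsmajer, and West~\cite{KP03} began the study of its list version. Kaul, Mudrock, Pelsmajer, and Reiniger~\cite{KM19} introduced a finer list version. They call $G$ \emph{proportionally $k$-choosable} if for each $k$-assignment $L$ there is a proper $L$-coloring in which a color lying in $\mu$ lists is used $\lfloor\mu/k\rfloor$ or $\lceil\mu/k\rceil$ times. The following theorem was recently proved by topological methods, and examples of Mudrock~\cite{M26} show that it is sharp.

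\begin{thm}[Grace and Mudrock~\cite{GM26}] \label{thm: GM}
If $G$ has an edge and $k\ge\Delta(G)+\col(G)-1$, then $G$ is proportionally $k$-choosable.
\end{thm}

These notions control one number for each color, namely the size of its class. Strong coloring, introduced by Alon~\cite{A92} and Fellows~\cite{F90}, asks for balance on many sets at once. The graph $G$ is \emph{strongly $k$-colorable} if, for each partition of $V(G)$ into blocks of size at most $k$, some proper $k$-coloring repeats no color within a block. It is \emph{strongly $k$-choosable} if such a coloring can be chosen from any $k$-assignment. Haxell proved that $3\Delta(G)-1$ colors suffice for strong coloring~\cite{H04}, and later that $(11/4+o(1))\Delta(G)$ colors do~\cite{H08}. The strong coloring conjecture (see~\cite{ABZ07}) predicts that $2\Delta(G)$ is enough.

A still stronger form of balance comes from geometry. Let $q\ge2$ and $d\ge1$ be integers, and suppose $G$ has exactly $(q-1)(d+1)+1$ vertices. Let $T$ be the simplex with vertex set $V(G)$. We call $G$ a \emph{$(q,d)$-Tverberg graph} if, for every continuous map $f:T\to\R^d$, there are pairwise disjoint independent sets $I_1,\ldots,I_q$ of $G$ such that the images under $f$ of the faces they span have a common point. In Proposition~\ref{pro: sharp} we recall how a single affine map encodes a partition into blocks of size $q-1$.

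The topological Tverberg theorem says that the edgeless graph is a $(q,d)$-Tverberg graph when $q$ is a prime power. It is due to B\'ar\'any, Shlosman, and Sz\H{u}cs~\cite{BSS81} for primes, and to \"Ozaydin~\cite{O87} and Volovikov~\cite{V96} in general. For every other $q$ it fails in some dimensions~\cite{BFZ19,MW15}, so prime powers are the natural range of the problem.

Hell~\cite{He08} found several families of Tverberg graphs: complete graphs $K_l$ with $2l<q+2$, stars $K_{1,l}$ with $l<q-1$, paths when $q>3$, cycles when $q>4$, and disjoint unions of these. For general graphs, Engstr\"om~\cite{E11} gave a local criterion which shows that $q>\Delta(G)(\Delta(G)+1)$ is sufficient.

\subsection{Paper Focus}

Since $\Delta(G)+1$ colors are enough for a proper coloring, one expects a linear bound in place of Engstr\"om's quadratic one. Engstr\"om and Nor\'en~\cite{EN14} proved a fixed-parameter version of the following conjecture.

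\begin{conj}[see~\cite{E11,EN14}] \label{conj: linear}
There is a constant $K$ with the following property. If $q$ is a prime power, $d\in\N$, and $G$ is a graph on $(q-1)(d+1)+1$ vertices with $q>K\Delta(G)$, then $G$ is a $(q,d)$-Tverberg graph.
\end{conj}

We prove Conjecture~\ref{conj: linear} and find the exact threshold, which turns out to be the quantity in Theorem~\ref{thm: GM}.

\begin{thm} \label{thm: main}
Let $q$ be a prime power, let $d\in\N$, and let $G$ be a graph on $(q-1)(d+1)+1$ vertices. If $q>\tau(G)$, then $G$ is a $(q,d)$-Tverberg graph. In particular, this holds if $q>\Delta(G)+\col(G)-1$, and hence if $q>2\Delta(G)$.
\end{thm}

Proposition~\ref{pro: sharp} shows that the last two bounds cannot be improved. For each of Hell's families, the condition $q>\tau(G)$ gives exactly the range stated above. Our method also yields a list coloring theorem.

\begin{thm} \label{thm: strong}
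If $k+1$ is a prime power and $k\ge\tau(G)$, then $G$ is strongly $k$-choosable.
\end{thm}

Thus the list form of the strong coloring conjecture holds whenever $2\Delta(G)+1$ is a prime power. Our argument needs this arithmetic hypothesis, and we do not settle that conjecture in general. A third application, to Kneser hypergraphs, is Corollary~\ref{cor: kneser}.

The proofs in~\cite{E11,GM26,He08} show that a suitable simplicial complex is highly connected. We prove no connectivity bound. Instead, we use the graph polynomial of Alon and Tarsi~\cite{AT92} to map an exact complex of modules into the chain complex of partial colorings of $G$. We then show that, after tensoring with a Steinberg module, this map splits in degree zero. That is enough for a Borsuk--Ulam argument in the manner of Dold~\cite{D83} and Volovikov~\cite{V96}. The use of this Steinberg module to split exact sequences comes from the work of Benson, Etingof, and Ostrik~\cite{BEO23} on tensor categories, and Lemma~\ref{lem: good} is essentially theirs. The idea of coloring blocks of size $q-1$ with $q$ colors and computing a degree appears in the colored Tverberg theorem of Blagojevi\'c, Matschke, and Ziegler~\cite{BMZ15}.

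Section~\ref{prelim} gives the background on complexes and modules and proves the splitting property. Section~\ref{main} proves Conjecture~\ref{conj: linear} and the other applications.

\section{Simplicial Complex and Module Preliminaries} \label{prelim}

From now on, $q=p^{\nu}$ with $p$ prime and $\nu\in\N$. We write $F$ for the algebraic closure of $\F_q$ and $\Gamma$ for the additive group of $\F_q$. All modules are finite-dimensional over $F$, and all tensor products are over $F$ with the diagonal action. Since $\Gamma$ is a $p$-group, every projective $\Gamma$-module is free, and so has dimension divisible by $q$.

\subsection{Simplicial Complexes with a Group Action}

A \emph{$\Gamma$-complex} is a finite abstract simplicial complex $Y$ with an action of $\Gamma$ on its vertices that takes simplices to simplices. Its geometric realization is denoted by $\|Y\|$. We call $Y$ \emph{fixed-point-free} if every nonempty simplex is moved by some element of $\Gamma$.

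Two examples will be used. In both, $\Gamma$ acts by addition in the second coordinate. The \emph{coloring complex} $X(G)$ has vertex set $V(G)\times\Gamma$. Its simplices are the sets $\{(v,c(v)):v\in U\}$, where $U\subseteq V(G)$ and $c:U\to\Gamma$ is a proper coloring of $G[U]$. Each nonzero element of $\Gamma$ moves each nonempty simplex, so $\Gamma$ acts freely on $\|X(G)\|$.

For $m\in\N$, the complex $\Sigma_m$ has vertex set $[m]\times\Gamma$, and its simplices are the sets that contain none of the sets $\{i\}\times\Gamma$. It is fixed-point-free, and its largest simplices have $m(q-1)$ vertices.

Let $C(Y)$ be the augmented oriented chain complex of $Y$ over $F$. We index it by number of vertices: $C_j(Y)$ is spanned by the oriented simplices with $j$ vertices, and $C_0(Y)=F$. A \emph{$\Gamma$-chain map} $C(Y')\to C(Y)$ is an equivariant chain map that is the identity in degree $0$. Every equivariant simplicial map induces one.

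\begin{obs} \label{obs: approx}
Suppose $Y$ is a $\Gamma$-complex and $h:\|X(G)\|\to\|Y\|$ is continuous and equivariant. Then there is a $\Gamma$-chain map $C(X(G))\to C(Y)$.
\end{obs}

\begin{proof}
Take an iterated barycentric subdivision $X'$ of $X(G)$ so fine that $h$ maps the open star of each vertex into the open star of some vertex of $Y$. Choose such a vertex of $Y$ for one vertex in each orbit, and extend the choice equivariantly. This is possible because the action is free. The result is an equivariant simplicial approximation $X'\to Y$. Compose its chain map with the subdivision chain map $C(X(G))\to C(X')$, which is also equivariant.
\end{proof}

The next lemma is the Borsuk--Ulam argument that we need.

\begin{lem} \label{lem: dold}
Let $S$ be a $\Gamma$-module that is free over every proper subgroup of $\Gamma$ and whose dimension is not divisible by $q$. Let $n\in\N$, and let $Y$ be a fixed-point-free $\Gamma$-complex whose simplices have at most $n$ vertices. Suppose
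\[
0\to N_n\to N_{n-1}\to\cdots\to N_0\to0
\]
is a complex of $\Gamma$-modules that is exact except possibly at $N_n$, and let $Z=\ker(N_n\to N_{n-1})$. Suppose $g:N\to C(Y)$ is an equivariant chain map such that $1_S\otimes g_0:S\otimes N_0\to S$ has an equivariant right inverse. Then $g(Z)\ne0$.
\end{lem}

\begin{proof}
Let $D=S\otimes C(Y)$. For $j\ge1$, the module $C_j(Y)$ is a direct sum of modules induced from one-dimensional modules $\chi$ of the stabilizers $H$ of simplices. Each such $H$ is a proper subgroup, so
\[
S\otimes\mathrm{Ind}_H^\Gamma\chi\cong\mathrm{Ind}_H^\Gamma(S|_H\otimes\chi)
\]
is free. Hence $D_j$ is free for $j\ge1$. Also, $D_0=S$ and $D_{n+1}=0$.

Assume that $g(Z)=0$. Extend $N$ by putting $N_{n+1}=Z$. The extended complex is exact, and $g$ is still a chain map when we set $g_{n+1}=0$. Choose an exact sequence $\cdots\to R_2\to R_1\to R_0\to0$ with $R_0=S$ and with $R_j$ free for $j\ge1$.

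Since $S\otimes N$ is exact, the right inverse of $1_S\otimes g_0$ extends to an equivariant chain map $R\to S\otimes N$. Since $R$ is exact and $D_j$ is free for $j\ge1$, the identity of $S$ extends to an equivariant chain map $D\to R$. Consider the composite
\[
R\longrightarrow S\otimes N\xrightarrow{\ 1_S\otimes g\ }D\longrightarrow R.
\]
It lifts the identity of $S$, so it induces the identity on $\Ext^n_\Gamma(S,M)$ for every $\Gamma$-module $M$. It also vanishes on $R_{n+1}$, which is the term that computes this group. So $\Ext^n_\Gamma(S,M)=0$ for every $M$, and $S$ has a finite resolution by projective modules. The alternating sum of their dimensions is $\dim S$ and is divisible by $q$, a contradiction.
\end{proof}

\subsection{Modules of Polynomials}

For $a\ge0$, let $\nabla_a$ be the space of polynomials in $F[x]$ of degree at most $a$. We regard it as the space of binary forms of degree $a$, so that $\SL_2(F)$ acts by
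\[
\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\cdot f(x)=(\beta x+\delta)^a f\left(\frac{\alpha x+\gamma}{\beta x+\delta}\right).
\]
We identify $\Gamma$ with the subgroup of $\SL_2(F)$ that acts by the translations $f(x)\mapsto f(x-c)$ for $c\in\F_q$. The module to which we apply Lemma~\ref{lem: dold} is the Steinberg module
\[
S=\nabla_{q/p-1}.
\]
When $q$ is prime, $S$ is the trivial module.

\begin{obs} \label{obs: free}
The module $S$ has dimension $q/p$ and is free over every proper subgroup of $\Gamma$.
\end{obs}

\begin{proof}
Every proper subgroup lies in a subgroup $H$ of order $q/p$. By interpolation, restricting polynomials to $H$ is an isomorphism from $S$ to the space of all functions $H\to F$. This space is the regular $H$-module, which is free over every subgroup of $H$.
\end{proof}

View $\nabla_a\otimes\nabla_b$ as a space of polynomials in $x$ and $y$. For $a,b\ge1$ there is an exact sequence of $\SL_2$-modules
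\begin{equation}\label{eq: seq}
0\longrightarrow\nabla_{a-1}\otimes\nabla_{b-1}\longrightarrow\nabla_a\otimes\nabla_b\longrightarrow\nabla_{a+b}\longrightarrow0,
\end{equation}
where the first map is multiplication by $x-y$ and the second sets $y=x$.

A rational $\SL_2$-module has a \emph{good filtration} if it has a filtration in which every quotient is isomorphic to some $\nabla_a$. This property is preserved by extensions. By~\eqref{eq: seq} and induction, it is also preserved by tensor products. We write $M^*$ for the dual of $M$ and $M^{[1]}$ for its Frobenius twist. We use the following standard facts, all of which are in Jantzen~\cite[Part~II, Chapters~2--4]{J03}.

\begin{enumerate}
\item[(F1)] The simple rational $\SL_2$-modules are the modules $L_\lambda$ of highest weight $\lambda\ge0$, and each is self-dual. Every composition factor of $\nabla_a$ is some $L_\lambda$ with $\lambda\le a$. If $\lambda\le p-1$ or $\lambda+1$ is a power of $p$, then $L_\lambda\cong\nabla_\lambda$.
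\item[(F2)] If $0\le\lambda_0\le p-1$ and $\lambda_1\ge0$, then $L_{\lambda_0+p\lambda_1}\cong L_{\lambda_0}\otimes L_{\lambda_1}^{[1]}$.
\item[(F3)] For every $a\ge0$, we have $\nabla_{p-1}\otimes\nabla_a^{[1]}\cong\nabla_{p-1+pa}$.
\item[(F4)] If $M^*$ and $M'$ have good filtrations, then $\Ext^1_{\SL_2}(M,M')=0$. That is, every exact sequence $0\to M'\to M''\to M\to0$ of rational $\SL_2$-modules splits.
\end{enumerate}

\begin{lem}[compare~\cite{BEO23}] \label{lem: good}
If $0\le a\le q-1$, then $S\otimes\nabla_a^*$ has a good filtration.
\end{lem}

\begin{proof}
By (F1), each composition factor of $\nabla_a^*$ is some $L_\lambda$ with $\lambda\le q-1$. Write $S_j=\nabla_{p^{j-1}-1}$, so that $S=S_\nu$. It suffices to show that $S_j\otimes L_\lambda$ has a good filtration whenever $\lambda\le p^j-1$. We use induction on $j$. For $j=1$, this module is $\nabla_\lambda$.

Let $j\ge2$, and write $\lambda=\lambda_0+p\lambda_1$ with $0\le\lambda_0\le p-1$. Then $\lambda_1\le p^{j-1}-1$. By (F1)--(F3),
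\[
S_j\otimes L_\lambda\cong\nabla_{\lambda_0}\otimes\nabla_{p-1}\otimes\left(S_{j-1}\otimes L_{\lambda_1}\right)^{[1]}.
\]
By induction, $S_{j-1}\otimes L_{\lambda_1}$ has a good filtration. By (F3), twisting this filtration and tensoring with $\nabla_{p-1}$ gives another good filtration. Tensoring with $\nabla_{\lambda_0}$ preserves the property, and the result follows.
\end{proof}

Now let $G$ be a graph, and fix a linear order on $V(G)$. The \emph{graph polynomial} of $G$ is
\[
P_G=\prod_{uv\in E(G),\ u<v}(x_u-x_v).
\]
It lies in $\bigotimes_{v}\nabla_{d_G(v)}$, where the factor for $v$ has variable $x_v$, and it is invariant under $\Gamma$. So evaluation at $P_G$ is an equivariant map
\[
\varepsilon_G:\bigotimes_{v\in V(G)}\nabla_{d_G(v)}^*\longrightarrow F,\qquad \varepsilon_G(\lambda)=\lambda(P_G).
\]
The following lemma is where the structure of $G$ enters the proof.

\begin{lem} \label{lem: split}
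If $\tau(G)<q$, then $1_S\otimes\varepsilon_G$ has a $\Gamma$-equivariant right inverse.
\end{lem}

\begin{proof}
We use induction on $|E(G)|$. If $G$ has no edges, then $\varepsilon_G$ is the identity of $F$. Otherwise, choose an edge $uv$ with $u<v$ such that $a=d_G(u)$ and $b=d_G(v)$ satisfy $a+b\le q-1$. Let $\pi$ be the dual of the first map in~\eqref{eq: seq}. Dualizing~\eqref{eq: seq} and tensoring with $S$ gives the exact sequence
\[
0\longrightarrow S\otimes\nabla_{a+b}^*\longrightarrow S\otimes\nabla_a^*\otimes\nabla_b^*\xrightarrow{\ 1_S\otimes\pi\ }S\otimes\nabla_{a-1}^*\otimes\nabla_{b-1}^*\longrightarrow0.
\]
The left term has a good filtration by Lemma~\ref{lem: good}. Since $S$ is self-dual by (F1), the dual of the right term is $S\otimes\nabla_{a-1}\otimes\nabla_{b-1}$, which also has a good filtration. By (F4) the sequence splits over $\SL_2$, and hence over $\Gamma$.

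Let $\pi'$ act as $\pi$ on the factors for $u$ and $v$ and as the identity on the other factors. Then $1_S\otimes\pi'$ has an equivariant right inverse. Since $P_G=(x_u-x_v)P_{G-uv}$, we have $\varepsilon_G=\varepsilon_{G-uv}\circ\pi'$. Finally, $\tau(G-uv)<q$, so $1_S\otimes\varepsilon_{G-uv}$ has an equivariant right inverse by induction. Composing the two right inverses completes the proof.
\end{proof}

\section{Proving Conjecture~\ref{conj: linear}} \label{main}

We begin by describing $C(X(G))$ in terms of functions. Let $A$ be the $\Gamma$-module of all functions $\Gamma\to F$. For $U\subseteq V(G)$, we identify $A^{\otimes U}$ with the space of functions on colorings $c:U\to\Gamma$. Orient each simplex of $X(G)$ by the order on $V(G)$, and note that $\Gamma$ preserves these orientations. Then $C_j(X(G))$ is the direct sum, over all $U$ with $|U|=j$, of the spaces of functions in $A^{\otimes U}$ that vanish on the improper colorings of $G[U]$.

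On the summand for $U$, the boundary map has one term for each $v\in U$. This term sums over the color of $v$ and has sign $(-1)^{|\{u\in U\,:\,u<v\}|}$. In particular, if $G$ has $n$ vertices, then every polynomial multiple of $P_G$ defines an element of $C_n(X(G))$.

All of our results follow from the next lemma.

\begin{lem} \label{lem: key}
Suppose $G$ has $n$ vertices and $\tau(G)<q$. Let $Y$ be a fixed-point-free $\Gamma$-complex whose simplices have at most $n$ vertices, and let $\phi:C(X(G))\to C(Y)$ be a $\Gamma$-chain map. Then there is a monomial $Q$, of degree at most $q-2-d_G(v)$ in each variable $x_v$, such that $\phi(QP_G)\ne0$.
\end{lem}

\begin{proof}
Write $d(v)=d_G(v)$. By~\eqref{eq: tau}, we have $d(v)\le q-2$ for every $v$; this is also clear if $G$ has no edges. Polynomials of degree at most $q-1$ are determined by their values on $\Gamma$, so we may regard them as elements of $A$. For each vertex $v$, define an equivariant map
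\[
\rho_v:A\to\nabla_{d(v)}^*,\qquad \rho_v(\alpha)(f)=\sum_{c\in\Gamma}\alpha(c)f(c).
\]
The pairing on the right is nondegenerate on $A$, so $\rho_v$ is surjective. Every polynomial of degree at most $q-2$ sums to zero over $\F_q$, so the kernel of $\rho_v$ contains $\nabla_{q-2-d(v)}$. Comparing dimensions shows that the kernel equals $\nabla_{q-2-d(v)}$.

Regard $\rho_v$ as a complex with $A$ in degree $1$ and $\nabla_{d(v)}^*$ in degree $0$. Let $N$ be the tensor product of these $n$ complexes, taken in the order on $V(G)$. Thus
\[
N_j=\bigoplus_{|U|=j}\Big(A^{\otimes U}\otimes\bigotimes_{v\notin U}\nabla_{d(v)}^*\Big).
\]
On the summand for $U$, the differential applies $\rho_v$ for each $v\in U$, with the same sign as in $C(X(G))$. By the K\"unneth formula, $N$ is exact except at $N_n$, and
\[
Z=\ker(N_n\to N_{n-1})=\bigotimes_{v\in V(G)}\nabla_{q-2-d(v)}.
\]

We now define a chain map $\psi:N\to C(X(G))$. Let $\alpha\in A^{\otimes U}$ and $\lambda\in\bigotimes_{v\notin U}\nabla_{d(v)}^*$. Applying $\lambda$ to the variables of $P_G$ outside $U$ leaves a polynomial $\lambda(P_G)$ in the variables $x_u$ with $u\in U$. Set
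\[
\psi(\alpha\otimes\lambda)=\alpha\cdot\lambda(P_G)\in A^{\otimes U},
\]
where the product is pointwise. If $uw$ is an edge of $G[U]$, then $x_u-x_w$ divides $P_G$, and so it divides $\lambda(P_G)$. Hence this function vanishes on improper colorings of $G[U]$ and is a chain of $X(G)$. The map $\psi$ is equivariant because $P_G$ is invariant.

To see that $\psi$ is a chain map, fix $v\in U$ and suppose $\alpha=\alpha_v\otimes\alpha'$ with $\alpha_v\in A$. The polynomial $\lambda(P_G)$ has degree at most $d(v)$ in $x_v$. Summing $\psi(\alpha\otimes\lambda)$ over the color of $v$ therefore gives
\[
\alpha'\cdot\sum_{c\in\Gamma}\alpha_v(c)\,\lambda(P_G)\big|_{x_v=c}
=\alpha'\cdot\big(\rho_v(\alpha_v)\otimes\lambda\big)(P_G)
=\psi\big(\alpha'\otimes\rho_v(\alpha_v)\otimes\lambda\big).
\]
Since the signs agree, $\psi$ commutes with the differentials.

In degree $0$, the map $\psi$ is $\varepsilon_G$, and so is $\phi\circ\psi$. By Observation~\ref{obs: free} and Lemma~\ref{lem: split}, we may apply Lemma~\ref{lem: dold} to $g=\phi\circ\psi$. It shows that $\phi(\psi(Z))\ne0$. In degree $n$, the map $\psi$ is multiplication by $P_G$. Since $Z$ is spanned by the monomials described in the statement, the lemma follows.
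\end{proof}

\begin{thm} \label{thm: index}
Suppose $G$ has $n$ vertices and $\tau(G)<q$. If $Y$ is a fixed-point-free $\Gamma$-complex and there is a continuous equivariant map $\|X(G)\|\to\|Y\|$, then $Y$ has a simplex with $n$ vertices.
\end{thm}

\begin{proof}
Observation~\ref{obs: approx} gives a $\Gamma$-chain map $\phi:C(X(G))\to C(Y)$. If $Y$ has no simplex with $n$ vertices, then $C_n(Y)=0$. So $\phi$ vanishes in degree $n$, contrary to Lemma~\ref{lem: key}.
\end{proof}

The standard test map now gives Theorem~\ref{thm: main}, and with it Conjecture~\ref{conj: linear}.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $n=(q-1)(d+1)+1$. Suppose that $f:T\to\R^d$ is continuous and that no $q$ pairwise disjoint independent sets span faces whose images share a point.

A point $z\in\|X(G)\|$ consists of positive weights, with total $1$, on the vertices of a properly colored subset of $V(G)$. For $c\in\Gamma$, let $\mu_c$ be the total weight of color $c$. If $\mu_c>0$, let $z_c\in T$ be the weighted average of the vertices of color $c$, and put
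\[
h_c(z)=(\mu_c,\ \mu_cf(z_c))\in\R^{d+1}.
\]
If $\mu_c=0$, put $h_c(z)=0$. Each $h_c$ is continuous because $f$ is continuous and bounded.

If the $q$ vectors $h_c(z)$ were all equal, then every $\mu_c$ would be $1/q$ and the points $f(z_c)$ would coincide. The color classes of $z$ would then contradict our choice of $f$. So the nonnegative numbers
\[
y_{i,c}(z)=h_c(z)_i-\min_{c'\in\Gamma}h_{c'}(z)_i\qquad(i\in[d+1],\ c\in\Gamma)
\]
are not all zero. For each $i$, at least one $y_{i,c}(z)$ is zero. Dividing these numbers by their sum gives the barycentric coordinates of a point of $\|\Sigma_{d+1}\|$.

We have constructed a continuous equivariant map $\|X(G)\|\to\|\Sigma_{d+1}\|$. The simplices of $\Sigma_{d+1}$ have at most $(d+1)(q-1)=n-1$ vertices, which contradicts Theorem~\ref{thm: index}. The last sentence of the theorem follows from~\eqref{eq: tau}.
\end{proof}

For sharpness, we use the examples that show Theorem~\ref{thm: GM} is sharp. For positive integers $a\le b$, the disjoint union of $a+b-1$ copies of $K_{a,b}$ has a partition into $a+b$ blocks of size $a+b-1$ such that no independent set meets every block. This is due to Szab\'o and Tardos~\cite{ST06} for $a=b$ and to Mudrock~\cite{M26} in general.

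\begin{pro} \label{pro: sharp}
Suppose $1\le a\le b$ and $q\le a+b$, and let $d=a+b-1$. There is a graph $G$ on $(q-1)(d+1)+1$ vertices with $\Delta(G)\le b$ and $\col(G)\le a+1$ that is not a $(q,d)$-Tverberg graph.
\end{pro}

\begin{proof}
In the example above, keep $q-1$ vertices from each block, and call the resulting blocks $B_1,\ldots,B_{d+1}$. Let $G$ be the subgraph they induce, together with a new isolated vertex $w$. Fix a $d$-simplex in $\R^d$. Let $f$ be the affine map that sends $B_i$ to its $i$th vertex and sends $w$ to its barycenter.

Suppose that $q$ pairwise disjoint independent sets span faces whose images contain a point $y$. Choose $i$ such that the $i$th barycentric coordinate of $y$ is positive. Each of the sets that avoids $w$ must meet $B_i$. Since $|B_i|=q-1$, one of the sets contains $w$ and misses $B_i$. A preimage of $y$ in that face must put positive weight on $w$, so all barycentric coordinates of $y$ are positive. Each of the other $q-1$ independent sets then meets every block, a contradiction.
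\end{proof}

Taking $a+b=q$ shows that the condition $q>\Delta(G)+\col(G)-1$ cannot be weakened for any prime power $q$. Taking $a=b=\lceil q/2\rceil$ shows that no constant smaller than $2$ works in Conjecture~\ref{conj: linear}.

We turn to list coloring. Here we use the monomial supplied by Lemma~\ref{lem: key}, together with the theorem of Alon and Tarsi~\cite{AT92}. It states that if the graph polynomial of $H$ has a monomial with nonzero coefficient and all exponents at most $k-1$, then $H$ has a proper $L$-coloring for every $k$-assignment $L$.

\begin{proof}[Proof of Theorem~\ref{thm: strong}]
Let $q=k+1$, and let $B_1,\ldots,B_m$ be the blocks of a partition of $V(G)$. By adding isolated vertices, we may assume that every block has exactly $k$ vertices. Order $V(G)$ so that each block is an interval. Let $H$ be obtained from $G$ by making each block a clique. We must show that $H$ is colorable from every $k$-assignment.

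Send the vertex $(v,c)$ of $X(G)$ to $(i,c)$, where $v\in B_i$. A block has only $q-1$ vertices, so this defines an equivariant simplicial map $X(G)\to\Sigma_m$. Let $\phi$ be its chain map. The simplices of $\Sigma_m$ have at most $mk=|V(G)|$ vertices. By Lemma~\ref{lem: key}, there is a monomial $Q$ such that $f=QP_G$ has degree at most $k-1$ in each variable and $\phi(f)\ne0$.

Let $\Pi$ be the group of permutations of $V(G)$ that preserve each block, and put
\[
\Alt f=\sum_{\pi\in\Pi}\sgn(\pi)\,\pi f.
\]
Consider a simplex of $\Sigma_m$ with $mk$ vertices. The assignments $V(G)\to\Gamma$ that map onto it form a single $\Pi$-orbit, and $f$ vanishes on those that are improper. So the coefficient of this simplex in $\phi(f)$ is, up to sign, the value of $\Alt f$ at one of these assignments. Hence $\Alt f\ne0$.

Let $x^\delta$ be the monomial that gives the vertices of each block the exponents $0,1,\ldots,k-1$ in order. Then
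\[
W=\prod_{i=1}^m\ \prod_{u,v\in B_i,\ u<v}(x_v-x_u)=\sum_{\pi\in\Pi}\sgn(\pi)\,\pi x^\delta.
\]
A monomial with two equal exponents in one block is sent to zero by $\Alt$, since its terms cancel in pairs. Every other monomial of $f$ has the form $\pi x^\delta$. Writing $f_\pi$ for the coefficient of $\pi x^\delta$ in $f$, we obtain $\Alt f=\beta W$, where $\beta=\sum_{\pi}\sgn(\pi)f_\pi$. Thus $\beta\ne0$.

Replacing each exponent $j$ of $x^\delta$ by $k-1-j$ has the same effect as reversing every block. It follows that the coefficient of $\prod_vx_v^{k-1}$ in $fW$ is $\pm\beta$, which is nonzero. Since $P_H$ divides $fW$, some monomial of $P_H$ has all exponents at most $k-1$ and a nonzero coefficient in $F$. Its integer coefficient is then also nonzero, and the theorem of Alon and Tarsi applies.
\end{proof}

In the language of equitable list coloring, Theorem~\ref{thm: strong} balances all the blocks of an arbitrary partition at once.

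\begin{cor} \label{cor: blocks}
Suppose $k+1$ is a prime power and $k\ge\Delta(G)+\col(G)-1$. For every $k$-assignment $L$ and every partition of $V(G)$, there is a proper $L$-coloring of $G$ that uses each color at most $\lceil|B|/k\rceil$ times on each block $B$.
\end{cor}

\begin{proof}
Divide each block $B$ into $\lceil|B|/k\rceil$ sets of size at most $k$, and apply Theorem~\ref{thm: strong}.
\end{proof}

Our last application concerns Kneser hypergraphs. Alon, Frankl, and Lov\'asz~\cite{AFL86} proved that if
\begin{equation}\label{eq: afl}
n\ge r(\ell-1)+t(r-1)+1,
\end{equation}
then every coloring of the $\ell$-subsets of an $n$-set with $t$ colors has $r$ pairwise disjoint sets of the same color. This bound is best possible. We show that it is enough to color the independent sets of a sparse graph.

\begin{cor} \label{cor: kneser}
Let $r,\ell,t\in\N$, and let $G$ be a graph on $n$ vertices, where $n$ satisfies~\eqref{eq: afl}. Suppose $r$ is divisible by a prime power $q>\tau(G)$. Then every coloring of the independent $\ell$-sets of $G$ with $t$ colors has $r$ pairwise disjoint sets of the same color.
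\end{cor}

\begin{proof}
First let $r=q$, and suppose that some coloring with colors in $[t]$ has no such sets. For a simplex $\sigma$ of $X(G)$, let $\kappa(\sigma)$ be the set of pairs $(j,c)\in[t]\times\Gamma$ such that $\{v:(v,c)\in\sigma\}$ contains an $\ell$-set of color $j$. By assumption, $\kappa(\sigma)$ is a simplex of $\Sigma_t$, possibly empty. The map $\kappa$ is equivariant and preserves inclusion. The simplices $\sigma$ with $\kappa(\sigma)=\emptyset$ form a subcomplex $X_0$, and each of them has at most $q(\ell-1)$ vertices.

Let $Y$ be the join of the barycentric subdivisions of $X_0$ and $\Sigma_t$. It is fixed-point-free, and its simplices have at most $q(\ell-1)+t(q-1)<n$ vertices. Send a nonempty simplex $\sigma$ to itself if $\sigma\in X_0$, and to $\kappa(\sigma)$ otherwise. This is an equivariant simplicial map from the barycentric subdivision of $X(G)$ to $Y$, contrary to Theorem~\ref{thm: index}.

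For $r=qr'$ with $r'\ge2$, we use the reduction from~\cite{AFL86}. Let $n'=q(\ell-1)+t(q-1)+1$. By the first case, every $n'$-subset of $V(G)$ contains $q$ pairwise disjoint independent $\ell$-sets of one color. Give the subset that color. Since
\[
r'(n'-1)+t(r'-1)+1=r(\ell-1)+t(r-1)+1\le n,
\]
the theorem of Alon, Frankl, and Lov\'asz gives $r'$ pairwise disjoint $n'$-subsets of the same color. Together they contain the required $r$ sets.
\end{proof}

For example, a set of vertices of a cycle is \emph{$s$-stable} if any two of its elements are at distance at least $s$. A conjecture of Ziegler~\cite{Z02} and of Alon, Drewnowski, and {\L}uczak~\cite{ADL09} predicts that for $s\le r$ it is enough to color the $s$-stable $\ell$-sets. Frick~\cite{Fr20} proved this for prime powers $r>6s-6$. The $s$-stable sets are the independent sets of a graph of maximum degree at most $2s-2$. So Corollary~\ref{cor: kneser} confirms the prediction whenever $r$ has a prime power divisor greater than $4s-4$.

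\end{document}
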